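\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}^+(\R^d)}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\dive}{\operatorname{div}}

\title[Entropy solutions and their initial measure]
{Nonnegative entropy solutions of multidimensional conservation laws\\ are not determined by their initial measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35L65, 35A02; Secondary: 35R06, 28A75.}
\keywords{Scalar conservation laws, Radon measures, entropy inequalities, initial traces, nonuniqueness, Kakeya sets.}

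\begin{document}

\begin{abstract}
We consider nonnegative entropy solutions of
$$
\left\{\begin{array}{ll}
u_t+\dive\varphi(u)=0&\quad\mbox{in }\R^d\times(0,\infty)\\
u=u_0\ge0&\quad\mbox{in }\R^d\times\{0\},
\end{array}\right.\leqno{(P)}
$$
where $u_0\ne0$ is a finite Radon measure, attained in the narrow sense. For $d=1$ a theorem of Liu and Pierre gives uniqueness among solutions which are bounded for positive times. We prove that, in the same class, for every $d\ge2$ and a generic smooth flux the datum determines nothing but the total mass. Every compactly supported $u_0$, smooth or singular, has solutions which at a prescribed time are arbitrarily close in $L^1$ to a prescribed nonnegative function of the same mass. We also construct a sublinear flux, with increasing and strictly concave components, for which every such datum has a continuum of solutions. For this flux, imposing the entropy inequalities up to $t=0$ restores uniqueness if and only if $u_0$ is absolutely continuous. The proofs rest on a construction of Kakeya type.
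\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the uniqueness of nonnegative solutions of
$$
\left\{\begin{array}{ll}
u_t+\dive\varphi(u)=0&\quad\mbox{in }\R^d\times(0,\infty)\smallskip\\
u=u_0&\quad\mbox{in }\R^d\times\{0\},
\end{array}\right.\leqno{(P)}
$$
when $u_0$ is a nonnegative finite Radon measure and $\varphi:[0,\infty)\to\R^d$ is smooth.

In one space dimension such measures are legitimate initial data. Liu and Pierre \cite[Theorem 1.1]{LP} proved that there is at most one nonnegative entropy solution which is bounded for positive times and tends narrowly to $u_0$ as $t\to0^+$. The sign condition is needed, since $N$-waves issue from the zero measure. If $\varphi$ grows at most linearly, the singular part of $u_0$ may survive \cite{DeS}. In this setting Bertsch, Smarrazzo, Terracina and Tesei \cite{BSTT1} constructed Radon measure-valued entropy solutions, and for a class of concave or convex fluxes they found two regimes. In the first, the solution becomes a bounded function at once and the theorem of Liu and Pierre applies. In the second, Dirac masses persist for a positive time. If the singular part consists of finitely many of them, uniqueness is then recovered by a compatibility condition at their location (see also \cite{BSTT2}).

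For $d\ge2$ less is known. Serre and Silvestre \cite{SS} proved an $L^1$--$L^\infty$ regularizing effect for the multidimensional Burgers equation, and Serre \cite{Se2} took up the programme of Liu and Pierre for this equation. He showed for $d=2$ that $\delta_0$ cannot have a unique solution which is also a limit of solutions with regularized data. He also obtained compactness for data with some regularity in one direction. This leaves room for a uniqueness theorem with milder fluxes, such as those of \cite{BSTT1}, or with less singular data. Some support comes from the theory of \emph{bounded} entropy solutions. These have a strong trace at $t=0$, and so they are determined by their weak initial trace (see \cite{CR,Va,Pa}, and \cite{EKKM} for a recent extension).

We show that no such theorem holds in any dimension $d\ge2$, however regular the datum may be. For a generic smooth flux, in the sense of Baire category, the following is true (Theorem \ref{th.gen}):
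$$
\parbox{0.86\textwidth}{\em For every compactly supported $u_0\ne0$ and every $t>0$, the values $u(t)$ of the solutions in the class of Liu and Pierre are $L^1$-dense in the set of all nonnegative functions with the same mass as $u_0$.}\leqno(*)
$$
In particular, for these fluxes source solutions exist, and a nonnegative entropy solution with a smooth weak initial trace need not have a strong one.

Statement $(*)$ requires unbounded speeds of propagation, but nonuniqueness does not. Theorem \ref{th.conc} gives a globally Lipschitz, sublinear flux, with increasing and strictly concave components, for which every compactly supported $u_0\neq0$ has a continuum of solutions. For this flux one can also use the stronger notion of solution of \cite{BSTT1}, in which the entropy inequalities contain the initial datum. Uniqueness then holds exactly when $u_0$ has no singular part (Theorem \ref{th.sing}). All our solutions are functions for $t>0$, so no compatibility condition on the singular part of $u(t)$ can exclude them.

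Unbounded entropy solutions are known to be nonunique for other reasons, namely growth as $|x|\to\infty$ \cite{GP} or dependence of the flux on $x$ \cite{GSV}. Those examples already occur for $d=1$. Our mechanism needs two space variables, and can be described as follows.

Mass stored at a very large height on a thin segment moves rigidly if the flux is affine at that height, and segments of different heights may have different velocities. A segment loses mass to the lower levels at a rate proportional to its length. A thin stack of parallel segments, however, loses mass only at a rate proportional to the length of the \emph{union} of their projections. We let the segments of a stack slide over one another along the tubes of a Kakeya configuration in the $(x,t)$-plane. While the tubes overlap, the stack travels almost without loss. At a prescribed time they separate, and all the mass falls to bounded levels almost at once. In this way mass can be carried to any place and deposited there. We then repeat the operation at higher and higher levels, on time intervals which accumulate at $t=0$.

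Several tools are borrowed. The tubes are those of the Besicovitch--Perron construction, in the form used by Keich \cite{Ke}. The use of overlapping tubes with disjoint continuations goes back to Fefferman \cite{Fe}. Lemma \ref{le.sup} localizes an argument of \cite{SS}, and Lemma \ref{le.per} is a variant of the compactness argument of \cite{CF}. The accumulation of steps at $t=0$ recalls Depauw's example \cite{Dep} for linear transport.

Section \ref{sec.pre} contains notation and auxiliary results, and Section \ref{sec.main} the statements. The basic construction is carried out in Section \ref{sec.ap}. It is iterated in Section \ref{sec.pr}, where the theorems are proven.

\section{Preliminaries}\label{sec.pre}

\subsection{Notation and the Kru\v zkov semigroup}
From now on $d\ge2$. We write $\M$ for the nonnegative finite Radon measures. For $\mu\in\M$, $\mu_s$ is the singular part and $\mu_r$ the density of the absolutely continuous part. \emph{Narrow} convergence means convergence against bounded continuous functions. Inequalities between functions hold almost everywhere, and those between vectors hold componentwise. The coordinate vectors are $e_1,\dots,e_d$, and $\|\cdot\|_p$ is the norm of $L^p(\R^d)$.

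A \emph{box} is a product of $d$ bounded intervals. A \emph{step function} is a finite sum $\sum a_i\chi_{Q_i}$ with $a_i>0$ and $Q_i$ boxes. For a step function $g$ we set
$$
\NN(g;H,\delta):=\Big\{w\in L^1(\R^d)\ \Big|\ 0\le w\le H,\ \int(w-g)^+\le\delta\Big\}.
$$
This set is closed in $L^1(\R^d)$ and increases with $g$.

A \emph{flux} is a locally Lipschitz map $\varphi:[0,\infty)\to\R^d$ with $\varphi(0)=0$. We put
$$
\Phi(u):=\max_{[0,u]}|\varphi| .
$$
For bounded $w\ge0$, let $S_tw=S^\varphi_tw$ be Kru\v zkov's entropy solution with datum $w$. It depends only on the restriction of $\varphi$ to $[0,\|w\|_\infty]$. We use the following classical facts (see \cite{Kr,Da}).

\begin{itemize}
\item[$(K_1)$] $\int(S_tw-S_t\tilde w)^+\le\int(w-\tilde w)^+$; in particular $S_t$ preserves order. If $w$ is integrable, then $t\mapsto S_tw$ is continuous in $L^1(\R^d)$ and has constant integral. The same holds for periodic functions, with means in place of integrals. If $\varphi$ is globally Lipschitz, the theory extends to nonnegative data in $L^1(\R^d)$.
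\item[$(K_2)$] Let $w,\tilde w$ take values in an interval on which $\varphi'$ belongs to a compact convex set $\mathcal C$. If $\Omega$ is open and $w\le\tilde w$ in $\Omega-t\mathcal C$, then $S_tw\le S_t\tilde w$ in $\Omega$.
\item[$(K_3)$] Let $g$ be a step function, and let $\varphi_m\to\varphi$ uniformly in $[0,\|g\|_\infty]$ with bounded Lipschitz constants. Then $S_t^{\varphi_m}g\to S_t^\varphi g$ in $L^1(\R^d)$, locally uniformly in $t\ge0$.
\end{itemize}

To obtain $(K_2)$ near a point $x_0\in\Omega$, one tests Kato's inequality with a nonincreasing function of ${\rm dist}\,(x,x_0-(t-s)\mathcal C)$, $0<s<t$. Property $(K_3)$ follows from the $BV$ estimate and uniqueness.

\subsection{Nondegenerate fluxes}
Wherever $\varphi$ is smooth we set
$$
W_\varphi:=\det\big(\varphi'',\varphi''',\dots,\varphi^{(d+1)}\big).
$$
We need two known results. The first is due to Lions, Perthame and Tadmor \cite{LPT}, and the second to Serre \cite{Se1}.

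\begin{theorem}\label{th.LPT}
Let $\varphi$ be smooth in $[0,K]$. Suppose that the set $\{\xi\in[0,K]\,|\,q_0+q\cdot\varphi'(\xi)=0\}$ is null for every nonzero $(q_0,q)\in\R\times\R^d$. Then the entropy solutions with values in $[0,K]$ form a relatively compact subset of $L^1_{\rm loc}(\R^d\times(0,\infty))$.
\end{theorem}

The hypothesis holds if $W_\varphi\ne0$ a.e.\ in $(0,K)$, since all derivatives of $q\cdot\varphi'$ vanish at any density point of the above set.

\begin{theorem}\label{th.Serre}
Let $A$ be a bounded, compactly supported field of symmetric positive semidefinite $(d+1)\times(d+1)$ matrices on $\R^{d+1}$. If its row-wise divergence is a finite measure, with total variation $\|{\rm Div}\,A\|$, then
$$
\int_{\R^{d+1}}(\det A)^{1/d}\le c_d\,\|{\rm Div}\,A\|^{1+1/d}.
$$
\end{theorem}

In the next two lemmata the flux is assumed to be nondegenerate on only a part of the range of the solution.

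\begin{lem}\label{le.sup}
Let the flux $\varphi$ be smooth, with $W_\varphi\ne0$, in an interval $[k_-,k_+]$, and let $H,t>0$. There is $\delta>0$ such that $S_tw\le k_+$ whenever
$$
w\in L^1(\R^d),\qquad 0\le w\le H,\qquad\int(w-k_-)^+\le\delta .
$$
The number $\delta$ depends on $\varphi$ only through bounds in $[k_-,k_+]$ for $1/|W_\varphi|$ and for the derivatives of $\varphi$ of order at most $d+2$.
\end{lem}

\begin{proof}
By $(K_1)$ we may assume that $w$ has compact support. Set $u(s):=S_sw$ and $\alpha(\xi):=(1,\varphi'(\xi))$. The vectors $\alpha,\alpha',\dots,\alpha^{(d)}$ have determinant $W_\varphi$. Hence, after decreasing $k_+$ if necessary, Taylor's formula gives
\begin{equation}\label{gram}
\int_k^{k'}\alpha\otimes\alpha\,d\xi\ge C^{-1}(k'-k)^{2d+1}\,{\rm Id}\qquad(k_-\le k<k'\le k_+).
\end{equation}

Let $Z_\xi:=\int_\xi^{\max\{u,\xi\}}\alpha$. The entropy inequality says that the space-time divergence of $Z_\xi$ is nonpositive. Thus, for $0\le s<s'$, the divergence of $Z_\xi\,\chi_{\R^d\times(s,s')}$ has total variation at most $2\int(u(s)-\xi)^+$. The $r$-th row of
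$$
A:=\int_k^{k'}\chi_{\{\xi<u\}}\,\alpha\otimes\alpha\,d\xi
$$
equals $\alpha_r(k)Z_k-\alpha_r(k')Z_{k'}+\int_k^{k'}\alpha_r'(\xi)Z_\xi\,d\xi$. We apply Theorem \ref{th.Serre} to $A\,\chi_{\R^d\times(s,s')}$ and use \eqref{gram} on the set $\{u\ge k'\}$. This gives
$$
\big|\{u\ge k'\}\cap(\R^d\times(s,s'))\big|\le C(k'-k)^{-C}\Big(\int(u(s)-k)^+\Big)^{1+1/d}.
$$

Now put $k_n:=k_+-2^{-n}(k_+-k_-)$, $s_n:=(1-2^{-n})t$ and $Y_n:=\int(u(s_n)-k_n)^+$. Since $\int(u(s)-k_{n+1})^+$ is nonincreasing in $s$,
$$
Y_{n+1}\le\frac{H}{s_{n+1}-s_n}\big|\{u\ge k_{n+1}\}\cap(\R^d\times(s_n,s_{n+1}))\big|\le C^{n+1}Y_n^{1+1/d}.
$$
If $Y_0$ is small enough, then $Y_n\to0$, and so $u(t)\le k_+$.
\end{proof}

\begin{lem}\label{le.per}
Let $0\le a<K_1<K_2$, and let the flux $\varphi$ be smooth, with $W_\varphi\neq0$ a.e., in $[0,K_1]$. Let $w_n$ take values in $[0,K_2]$, be periodic in each variable with period $\rho_n\to0$, and have mean $a$. Then $S_tw_n\to a$ in $L^1_{\rm loc}(\R^d)$ for every $t>0$.
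\end{lem}

\begin{proof}
Denote means by $\langle\cdot\rangle$. Consider first periodic functions $\tilde w_n$ with the same periods, with values in $[0,K_1]$, and with $\langle\tilde w_n\rangle\to\tilde a$. The solutions $S_t\tilde w_n$ converge to $\tilde a$ weakly, hence strongly by Theorem \ref{th.LPT}. Since $\langle|S_t\tilde w_n-\tilde a|\rangle$ is nonincreasing in $t$, it tends to zero for every $t>0$.

Let $m(t)$ be the largest $m\in[0,a]$ such that $\langle(m-S_tw_n)^+\rangle\to0$. With $\theta:=(K_1-a)/K_2$ we have
$$
\min\{\xi,K_1\}\ge m+\theta(\xi-m)-(m-\xi)^+\qquad(0\le\xi\le K_2,\ 0\le m\le a).
$$
Let $0<s<t$ and $\tilde w_n:=\min\{S_sw_n,K_1\}$. Then $\liminf\langle\tilde w_n\rangle\ge m(s)+\theta(a-m(s))$. Since $S_tw_n\ge S_{t-s}\tilde w_n$, the first part, applied along subsequences, gives
$$
a-m(t)\le(1-\theta)(a-m(s)).
$$
Using arbitrarily many intermediate times we get $m(t)=a$. Since $\langle S_tw_n\rangle=a$, the claim follows.
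\end{proof}

For $K\ge0$ let $\Theta_K$ be the smooth flux which vanishes in $[0,K]$ and whose $r$-th component has second derivative $-\exp(-ru-1/(u-K))$ for $u>K$. Its components are concave, and $\Theta_K'$ has a finite negative limit at infinity.

\begin{lem}\label{le.pert}
Let $\varphi$ be a smooth flux. For a.e.\ $s\in\R$ we have $W_{\varphi+s\Theta_K}\ne0$ a.e.\ in $(K,\infty)$.
\end{lem}

\begin{proof}
For fixed $u>K$, $W_{\varphi+s\Theta_K}(u)$ is a polynomial in $s$ with leading coefficient $W_{\Theta_K}(u)$. This coefficient is a nonzero multiple of the Wronskian of $e^{-u},\dots,e^{-du}$, so it does not vanish. Fubini's theorem gives the result.
\end{proof}

\subsection{Two elementary lemmata}
The first lemma is a case of the classical decay estimate for convex fluxes in one dimension.

\begin{lem}\label{le.1d}
Let $c,h,t>0$, and let $w\ge0$ be a bounded, integrable entropy solution of $w_t+c\,[(w-h)^+]_y=0$ in $\R\times(0,\infty)$. If $\int_\R w(y,0)\,dy<cht$, then $w(\cdot,t)\le h$.
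\end{lem}

\begin{proof}
Set $p:=(w-h)^+$ and $q:=\min\{w,h\}$. The entropy inequality gives $p_t+cp_y\le0$, and then the equation gives $q_t\ge0$. Suppose that $E:=\{p(\cdot,t)>0\}$ is not null. For $0<s<t$ we have $p(\cdot,t-s)>0$ in $E-cs$. Hence $q(\cdot,t-s)=h$, and so $q(\cdot,t)=h$, in $E-cs$. If $y_0$ is a density point of $E$, then every point of $(y_0-ct,y_0)$ is a density point of $\{q(\cdot,t)=h\}$. Thus the mass of $w$ is at least $cht$, a contradiction.
\end{proof}

For $\kappa\in(0,1)$, $n\in\N$ and $\omega\in\{0,1\}^n$ define
$$
\gamma_\omega(s):=\sum_{k=1}^n\omega_k2^{-k}\Big(s-\frac kn\Big),\qquad
\Gamma_\omega(s):=\big[\gamma_\omega(s),\,\gamma_\omega(s)+\kappa2^{-n-1}\big].
$$
The slopes $\gamma_\omega'$ lie in $[0,1)$, and $\Gamma_\omega(s)\subset[-2,3]$ for $0\le s\le2$.

\begin{lem}\label{le.kak}
$(i)$ $\int_0^1\big|\bigcup_\omega\Gamma_\omega(s)\big|\,ds\le3/n$.

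\noindent $(ii)$ For $s\ge1+\kappa$ the intervals $\Gamma_\omega(s)$ are at mutual distance at least $\kappa2^{-n-1}$.
\end{lem}

\begin{proof}
$(i)$ Let $(k-1)/n\le s\le k/n$. Once $\omega_1,\dots,\omega_{k-1}$ are fixed, $\gamma_\omega(s)$ varies in an interval of length at most $\sum_{l\ge k}2^{-l}(l-k+1)/n=2^{2-k}/n$. Hence the union has measure at most $2/n+2^{k-1-n}$. It remains to multiply by $1/n$ and sum over $k$.

$(ii)$ If $\omega$ and $\omega'$ first differ at the index $k$, then
$$
|\gamma_\omega(s)-\gamma_{\omega'}(s)|\ge\Big(s-\frac kn\Big)\Big(2^{-k}-\sum_{l=k+1}^n2^{-l}\Big)\ge\kappa2^{-n}. \qedhere
$$
\end{proof}

\section{Main results}\label{sec.main}

Let $\mathcal X$ be the Fr\'echet space of smooth fluxes, with the topology of locally uniform convergence of all derivatives. The fluxes in our theorems satisfy
$$
\varphi\in\mathcal X,\qquad W_\varphi\ne0\ \text{ a.e.\ in }(0,\infty).\leqno(H_1)
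$$

\subsection{Definition of solution}

\begin{definition}\label{de.sol}
Let $u_0\in\M$. An \emph{entropy solution} of $(P)$ is a nonnegative function $u\in C((0,\infty);L^1(\R^d))$ such that:

\noindent$(i)$ $\varphi(u)\in L^1(\R^d\times(0,T))$ for every $T>0$;

\noindent$(ii)$ the equation and Kru\v zkov's entropy inequalities hold in $\mathcal D'(\R^d\times(0,\infty))$;

\noindent$(iii)$ $u(t)\to u_0$ narrowly as $t\to0^+$.

\noindent We call $u$ \emph{regular} if it is bounded in $\R^d\times(\tau,\infty)$ for every $\tau>0$.
\end{definition}

Regular entropy solutions belong to the $d$-dimensional version of the uniqueness class of \cite{LP}. In the language of \cite{BSTT1}, their waiting time is zero. They satisfy $u(t)=S_{t-s}u(s)$ for $0<s<t$. By $(i)$ and $(iii)$, they also satisfy the weak formulation of $(P)$ including the initial term.

\subsection{Generic fluxes}

\begin{theorem}\label{th.gen}
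There is a residual set $\mathcal G\subset\mathcal X$ of fluxes satisfying $(H_1)$ with the following property. Let $\varphi\in\mathcal G$, let $u_0\in\M$ be nonzero and compactly supported, and let $u_*\in L^1(\R^d)$ be nonnegative with $\int u_*=u_0(\R^d)$. Then for all $t_*>0$ and $\eta>0$ problem $(P)$ has a regular entropy solution $u$ such that
$$
\|u(t_*)-u_*\|_1<\eta .
$$
Moreover, $u(t)\to0$ in measure as $t\to0^+$.
\end{theorem}

The last assertion applies in particular to $u_0\in C_c^\infty(\R^d)$. Hence boundedness cannot be replaced by nonnegativity and finite mass in the strong trace theorems of \cite{Va,Pa}.

\subsection{Concave sublinear fluxes}
We now add an assumption modelled on the sublinear case of \cite{BSTT1}:
$$
\text{the components of $\varphi$ are increasing and strictly concave,}\quad\lim_{u\to\infty}\varphi'(u)=0.\leqno(H_2)
$$
Under $(H_1)$-$(H_2)$ the flux is globally Lipschitz and $\varphi(u)/u\to0$ as $u\to\infty$.

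\begin{theorem}\label{th.conc}
There is a flux $\varphi$ satisfying $(H_1)$-$(H_2)$ with the following property. For every nonzero, compactly supported $u_0\in\M$, problem $(P)$ has regular entropy solutions $u^\sigma$, $\sigma\in\{0,1\}^\N$, such that $u^\sigma(t)\to0$ in measure as $t\to0^+$, and
\begin{equation}\label{far}
\lim_{t\to0^+}\|u^\sigma(t)-u^{\sigma'}(t)\|_1=2\,u_0(\R^d)\qquad\text{if }\sigma\ne\sigma'.
\end{equation}
\end{theorem}

The entropy inequalities of \cite[Definition 3.2]{BSTT1} contain the initial datum. For a solution which is a function for $t>0$, their $d$-dimensional form is
\begin{equation}\label{ent0}
\int_0^\infty\!\!\!\int\big[E(u)\zeta_t+F(u)\cdot\nabla\zeta\big]\,dxdt\ge-\int E(u_{0r})\,\zeta(\cdot,0)\,dx-C_E\int\zeta(\cdot,0)\,du_{0s}.
\end{equation}
Here $E$ is any convex function with bounded derivative, $F'=E'\varphi'$, $C_E:=\lim_{u\to\infty}E(u)/u$, and $0\le\zeta\in C^1_c(\R^d\times[0,\infty))$.

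\begin{theorem}\label{th.sing}
Let $\varphi$ be the flux of Theorem \ref{th.conc}, and let $u_0\in\M$ be arbitrary. If $u_{0s}=0$, exactly one entropy solution of $(P)$ satisfies \eqref{ent0}. If $u_{0s}\neq0$, a continuum of entropy solutions satisfies \eqref{ent0}. These can be taken regular when $u_0$ is singular and compactly supported.
\end{theorem}

\begin{remark}
Each of these solutions is a limit of Kru\v zkov solutions whose data belong to $C_c^\infty(\R^d)$ and converge narrowly to $u_0$. To see this, approximate $u(1/k)$ in $L^1(\R^d)$. Thus being a limit of such approximations is not a selection criterion.
\end{remark}

\begin{remark}
The proofs exploit the freedom to choose $\varphi$ at large values of $u$. They say nothing about a prescribed polynomial flux, or about the vanishing viscosity limit. On the other hand, $\varphi$ may be prescribed on any bounded interval. Theorem \ref{th.gen} remains true, with the same proof, in the closed set of fluxes which agree in $[0,K]$ with a given flux satisfying $(H_1)$.
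\end{remark}

\section{Approximating problems}\label{sec.ap}

In this section we look for bounded data, supported in prescribed boxes, whose mass is found at time $T$ in prescribed translates of these boxes.

A \emph{delivery problem} $(D)$ consists of numbers $T>0$ and $\ep\in(0,1)$, a coordinate vector $e$, and triples $(a_i,Q_i,\vv_i)$, $i=1,\dots,I$. Here $a_i>0$, the $Q_i$ are boxes, which may overlap, and the $\vv_i\in\R^d$ are velocities whose differences are all parallel to $e$. For $J\subseteq\{1,\dots,I\}$ we set
$$
a:=\sum_{i=1}^Ia_i,\qquad\bar v:=\max_i|\vv_i|,\qquad f_J:=\sum_{i\in J}a_i\chi_{Q_i}.
$$
For any family $(g_i)$ we write $g_J:=\sum_{i\in J}g_i$. The index $J$ is omitted when $J=\{1,\dots,I\}$.

\begin{definition}\label{de.D}
Step functions $g_1,\dots,g_I$ \emph{solve $(D)$ for the flux $\varphi$} if:
\begin{itemize}
\item[$(D_1)$] $g_i=0$ outside $Q_i-T\vv_i$, and $\int g_i>(1-\ep)a_i|Q_i|$; the sets $\{g_i>0\}$ are pairwise disjoint and have total measure less than $\ep$;
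\item[$(D_2)$] $\int(S_Tg_J-f_J)^+<\ep$ for every $J$;
\item[$(D_3)$] $\|S_{T'}g\|_\infty<a+1$ for some $T'<T$;
\item[$(D_4)$] $\int_0^T\!\int\Phi(S_tg_J)<T\bar v\int f_J+\ep$ for every $J$.
\end{itemize}
\end{definition}

In the iteration, $(D_3)$ will give boundedness for positive times and $(D_4)$ will give integrability of the flux up to $t=0$. Conditions $(D_2)$-$(D_4)$ persist when the $g_i$ are decreased. They are also stable in the following sense.

\begin{lem}\label{le.stab}
Let the flux $\varphi$ be smooth, with $W_\varphi\ne0$ a.e., in $[0,a+1]$, and let $(g_i)$ solve $(D)$ for $\varphi$.

\noindent$(i)$ For every $H>0$ there is $\delta>0$ such that, for all $J$ and all $w\in\NN(g_J;H,\delta)$,
\begin{equation}\label{stab}
S_Tw\in\NN(f_J;a+1,\ep),\qquad\int_0^T\!\!\!\int\Phi(S_tw)\le T\bar v\int f_J+\ep .
\end{equation}

\noindent$(ii)$ Let $\varphi_m\to\varphi$ as in $(K_3)$ and also in $C^\infty([0,a+1])$. Then $(g_i)$ solves $(D)$ for $\varphi_m$ when $m$ is large.
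\end{lem}

\begin{proof}
Choose an interval $[k_-,k_+]\subset(\|S_{T'}g\|_\infty,a+1)$ in which $W_\varphi\neq0$.

$(i)$ By $(K_1)$ we have $\int(S_tw-S_tg_J)^+\le\delta$ for all $t$. In particular $\int(S_{T'}w-k_-)^+\le\delta$, and Lemma \ref{le.sup} gives $S_Tw\le a+1$ for small $\delta$. The other assertions follow from the strict inequalities $(D_2)$ and $(D_4)$, since $\Phi$ is nondecreasing and Lipschitz in $[0,H]$.

$(ii)$ By $(K_3)$, conditions $(D_2)$ and $(D_4)$ hold for large $m$, and $\int(S^{\varphi_m}_{T'}g-k_-)^+\to0$. Lemma \ref{le.sup} applies with $H=\|g\|_\infty$ and with $\delta$ independent of large $m$. It gives $(D_3)$ at time $(T'+T)/2$.
\end{proof}

The following proposition is the main step of the paper. For a flux with concave components we write $\varphi'(\infty):=\lim_{u\to\infty}\varphi'(u)$.

\begin{prop}\label{pr.key}
Let $\varphi$ satisfy $(H_1)$, with $\varphi'$ bounded. Let $K_0>0$ and a problem $(D)$ be given.

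\noindent$(i)$ There is a flux $\psi$ satisfying $(H_1)$, with $\psi'$ bounded and $\psi=\varphi$ in $[0,K_0]$, for which $(D)$ has a solution.

\noindent$(ii)$ Suppose in addition that $\varphi$ has concave components, and that $V,V'\in\R^d$ satisfy
$$
\varphi'(\infty)\ge V,\qquad\vv_i\in V-(0,\infty)\,e,\qquad\vv_i>V'\qquad(i=1,\dots,I).
$$
Then $\psi$ can be chosen with concave components and with $V'\le\psi'(\infty)<V$.
\end{prop}

\begin{proof}
We first solve $(D)$ for a flux $\tilde\psi$ which is piecewise affine at large values. In the last step we smooth it.

\smallskip
\noindent\emph{Step 1. Coordinates and fixed parameters.}
Write $\vv_i=V+v_ie$ with $v_i\in\R$. In case $(ii)$ we use the given $V$, so that $v_i<0$. In this proof points of $\R^d$ are written $X=(x,y,z)$. The $x$-axis has direction $e$, the $y$-axis has direction $-e'$ for some other coordinate vector $e'$, and $z\in\R^{d-2}$.

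We work in a moving frame: we replace $u(X,t)$ by $u(X+(t-T)V,t)$ and subtract $Vu$ from all fluxes. The box in $(D_1)$ becomes $Q_i-Tv_ie$, while $(D_2)$ and $(D_3)$ are unchanged. The function $\Phi$ in $(D_4)$ always refers to the original frame.

Set $L:=\|\varphi'\|_\infty+|V|+\bar v+1$, with $\varphi$ in the original frame. Let $Q_i^\kappa$ be the closed $7\kappa LT$-neighbourhood of $Q_i$. Fix $\kappa\in(0,1/3)$ so small that
\begin{equation}\label{kappa}
\sum_ia_i|Q_i^\kappa\setminus Q_i|<\ep,\qquad3\kappa LT\int f<\ep .
\end{equation}
Then fix
$$
\tau:=\frac T{1+3\kappa},\qquad h:=\frac{256\,aI}{\kappa^2},\qquad K_1:=\max\{K_0,a+1\}+1,\qquad K_2:=K_1+h .
$$
Three parameters remain: a small $\Delta>0$, a large $n\in\N$ and a large $\Lambda$. They will be chosen in this order. Constants $C$ do not depend on them.

\smallskip
\noindent\emph{Step 2. The flux and the data.}
Put $c:=\Delta/(4\tau)$. Number the pairs $(i,\omega)\in\{1,\dots,I\}\times\{0,1\}^n$ by $j=1,\dots,N$, in such a way that the speeds
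$$
\nu_j:=v_i+\frac{\Delta}{8\tau}\,\gamma_\omega'
$$
are nonincreasing in $j$. We call $i$ the \emph{class} of $j$. Let $H_j:=\Lambda^jK_2$ for $j=0,\dots,N$. Define the Lipschitz flux $\tilde\psi$ by
$$
\tilde\psi=\varphi\ \text{ in }[0,K_1],\qquad\tilde\psi'=0\ \text{ in }(K_1,K_2),\qquad\tilde\psi'=(\nu_j,c,0)\ \text{ in }(H_{j-1},H_j),
$$
with the last slope continued beyond $H_N$. For small $\Delta$ its Lipschitz constant is at most $L$ in both frames. Its restriction to $[0,K_2]$ does not depend on $\Delta$, $n$, $\Lambda$. In Steps 2--5, $S_t$ refers to $\tilde\psi$.

For $j$ corresponding to $(i,\omega)$ set
$$
\lambda_i:=\frac{16\,a_iI\Delta}\kappa,\qquad\ell_j:=\frac{\lambda_i}{H_j},\qquad y_j:=\sum_{j'<j}\ell_{j'},\qquad\ell:=\sum_{j=1}^N\ell_j,
$$
and define two subsets of $\R$:
$$
X_j(t):=\Delta\Z+v_it+\frac\Delta8\,\Gamma_\omega\Big(\frac t\tau\Big),\qquad Y_j(t):=(i+I\Z)\Delta+ct+[y_j,y_j+\ell_j).
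$$
They move with speeds $\nu_j$ and $c$, respectively. Since $H_{j-1}\ell_j=\lambda_i/\Lambda$, for fixed $\Delta$ and $n$ we have
\begin{equation}\label{theta}
\theta:=3K_2\ell+\sum_{j=1}^NH_{j-1}\ell_j\to0\qquad\text{as }\Lambda\to\infty .
\end{equation}
We take $\Lambda$ so large that $\ell<\Delta/4$. Then the sets $Y_j(t)$ are pairwise disjoint. For $0\le t\le2\tau$, the \emph{lane} $[l\Delta,(l+1)\Delta)$, $l\in\Z$, meets only those of class $i\equiv l \pmod I$, and it meets them within $l\Delta+ct+[0,\ell)$.

Let $b(y,t):=H_{j-1}$ if $y\in Y_j(t)$ for some $j$, and $b(y,t):=K_2$ otherwise. Given any measurable sets $E_j\subseteq\R\times Y_j(0)\times\R^{d-2}$, the function
\begin{equation}\label{exact}
U(X,t):=\begin{cases}H_j&\text{if }X\in E_j+t(\nu_j,c,0)\text{ for some }j,\\ b(y,t)&\text{otherwise}\end{cases}
\end{equation}
is an entropy solution. Indeed, $U\ge K_2$, so in the variables $(x,y-ct,z)$ the equation is a one-dimensional law in $x$ with parameters. On each line parallel to the $x$-axis, $U$ is either constant or takes values in a single interval $[H_{j-1},H_j]$, where the flux is affine.

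Finally, set
$$
G_i(t):=\sum_{j\text{ of class }i}H_j\,\chi_{X_j(t)}(x)\,\chi_{Y_j(t)}(y),\qquad g_i:=G_i(0)\,\chi_{Q_i-Tv_ie}.
$$
Let $F_i(t)\le G_i(t)$ be the function obtained from $g_i$ by translating each set $\{g_i=H_j\}$ by $t(\nu_j,c,0)$. The function $G_i(t)$ is $I\Delta$-periodic in each variable, and its mean is
$$
2^n\cdot\frac{\kappa2^{-n-1}}8\cdot\frac{\lambda_i}{I\Delta}=a_i .
$$
Hence $\int g_i\to a_i|Q_i|$ as $\Delta\to0$, uniformly in $n$ and $\Lambda$. Different classes occupy different lanes, and $|\{g>0\}|\le H_1^{-1}\int g$. Thus $(D_1)$ holds for small $\Delta$ and large $\Lambda$.

\smallskip
\noindent\emph{Step 3. Up to time $\tau$ almost no mass is lost.}
We claim that, for every $J$,
\begin{equation}\label{flight}
\limsup_{\Lambda\to\infty}\ \sup_{0\le t\le\tau}\int\big(S_tg_J-F_J(t)\big)^+\le\frac C{n\Delta}.
\end{equation}
Let $u(t):=S_tg_J$. For $t\le T$ it vanishes outside a fixed cube $\mathcal Q=[-R,R]^d$. Comparison with \eqref{exact} gives
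\begin{equation}\label{upper}
u\le F_J\ \text{ in }\{F_J>0\},\qquad u\le b\ \text{ in }\{F_J=0\}.
\end{equation}

By Lemma \ref{le.kak}-$(i)$ there are Lipschitz functions $\alpha_i:\R\times[0,\tau]\to[0,1]$, independent of $\Lambda$, such that
$$
\alpha_i(\cdot,t)=1\ \text{ in }X_j(t)\text{ for all $j$ of class $i$},\qquad\int_0^\tau\!\!\!\int_{-R}^R\alpha_i\,dxdt\le\frac Cn .
$$
Let $\beta$ equal $1$ in $[0,\ell]$, vanish outside $[-\ell,2\ell]$, and be affine on the two remaining intervals. Put
$$
\zeta(X,t):=\sum_{i=1}^I\ \sum_{l\in i+I\Z}\alpha_i(x,t)\,\beta(y-l\Delta-ct).
$$
Then $0\le\zeta\le1$, and $\zeta=1$ in $\{F_J>0\}$. In particular, the derivatives of $\zeta$ vanish a.e.\ in that set. We test the equation with $1-\zeta$ and use \eqref{upper}. For $t\le\tau$ this gives
\begin{equation}\label{test}
\int u(t)(1-\zeta(t))\le(1+L)\int_0^\tau\!\!\!\int_{\mathcal Q}b\,\big(|\zeta_t|+|\nabla\zeta|\big).
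\end{equation}

At most $C/\Delta$ values of $l$ contribute, and for each of them
$$
\int_\R b(y,t)\,\beta(y-l\Delta-ct)\,dy\le\theta .
$$
By \eqref{theta}, the terms in \eqref{test} where a derivative falls on $\alpha_i$ tend to zero as $\Lambda\to\infty$. So does $\sup_t\int_{\mathcal Q}b\,\zeta$. In the terms where it falls on $\beta$ we have $b=K_2$ and $\int|\beta'|=2$, so these terms are bounded by $C/(n\Delta)$. By \eqref{upper} we have $(u-F_J)^+\le u(1-\zeta)+b\,\zeta\chi_{\mathcal Q}$, and \eqref{flight} follows.

\smallskip
\noindent\emph{Step 4. Shortly after time $\tau$ nothing remains above the level $K_2$.}
Let $t_0\in\{0,\tau\}$ and $\bar u(t):=S_{t-t_0}\max\{K_1,G(t_0)\}$. We claim that, for large $\Lambda$,
\begin{equation}\label{land}
\bar u\big((1+2\kappa)\tau\big)\le K_2 .
\end{equation}
The values of $\bar u$ lie in $[K_1,H_N]$, where $\tilde\psi'\in\mathcal C:=[-L,L]\times[0,c]\times\{0\}$. By $(K_2)$,
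\begin{equation}\label{ahead}
\bar u=K_1\qquad\text{if }y\in\Delta\Z+(ct+\ell,\Delta),\quad t_0\le t\le2\tau .
\end{equation}
By Lemma \ref{le.kak}-$(ii)$, for $(1+\kappa)\tau\le t\le2\tau$ all the intervals which make up the sets $X_j(t)$ of a given class are at mutual distance at least $\varrho:=\kappa2^{-n-4}\Delta$.

Choose $m\in\N$ so large that $\delta:=\kappa\tau/(2m)$ satisfies $2L\delta<\varrho$. The choice of $h$ gives $ch\delta\ge2\lambda_i/m$ for all $i$. Since $m$ does not depend on $\Lambda$, by \eqref{theta} we may assume that
\begin{equation}\label{budget}
\theta+\lambda_i/m<ch\delta\qquad(i=1,\dots,I).
\end{equation}
Set $\tau_p:=(1+\kappa)\tau+p\delta$. For $p=0,\dots,m$ let $U_p$ be the solution \eqref{exact} with
$$
E_j=X_j(0)\times\Big((i+I\Z)\Delta+\big[y_j,\,y_j+(1-p/m)\ell_j\big)\Big)\times\R^{d-2}.
$$
We show by induction that $\bar u(t)\le U_p(t)$ for $t\ge\tau_p$. For $p=0$ this follows by comparison at time $t_0$.

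Suppose that it holds for some $p<m$. Fix $j$, of class $i$, and a lane of this class. After a translation the lane is $[0,\Delta)$. Fix also one of the moving intervals $\Xi(t)$ which make up $X_j(t)$. Set
$$
\bar y:=c\tau_p+y_j+\Big(1-\frac{p+1}m\Big)\ell_j,
$$
$$
w_0(y):=\big(b(y,\tau_p)-K_1\big)\chi_{(\bar y,\,c\tau_p+\ell)}(y)+(H_j-H_{j-1})\chi_{(\bar y,\,\bar y+\ell_j/m)}(y).
$$
The open $\varrho$-neighbourhood of $\Xi(\tau_p)$ meets no other set $X_{j'}(\tau_p)$ of class $i$. Hence the induction hypothesis and \eqref{ahead} give
$$
\bar u(\tau_p)\le K_1+w_0(y)\qquad\text{if }{\rm dist}\,(x,\Xi(\tau_p))<\varrho,\quad\bar y<y<\Delta .
$$
The solution with datum $K_1+w_0(y)$ is $K_1+w(y,t)$, where $w$ solves the equation of Lemma \ref{le.1d}. We have $\int w_0\le\theta+\lambda_i/m$, so \eqref{budget} and that lemma give $K_1+w(\cdot,\delta)\le K_2$. Since $2L\delta<\varrho$, property $(K_2)$ yields
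$$
\bar u(\tau_{p+1})\le K_2\qquad\text{if }x\in\Xi(\tau_{p+1}),\quad\bar y+c\delta<y<\Delta .
$$
As $j$, the lane and $\Xi$ vary, these regions cover the set where $U_{p+1}(\tau_{p+1})\ne U_p(\tau_{p+1})$. Thus $\bar u\le U_{p+1}$ at time $\tau_{p+1}$, hence at all later times. This completes the induction.

We have obtained $\bar u(t)\le U_m(t)=b(\cdot,t)$ for $t\ge\tau_m$. We repeat the comparison once more in each lane, now for all $x$, with $\bar y:=c\tau_m$ and without the second term in $w_0$. It gives $\bar u(\tau_{m+1})\le K_2$ for $c\tau_{m+1}<y<\Delta$. In the rest of the lane $b(\cdot,\tau_{m+1})=K_2$. Since $\tau_{m+1}\le(1+2\kappa)\tau$, \eqref{land} follows.

\smallskip
\noindent\emph{Step 5. The functions $g_i$ solve $(D)$ for $\tilde\psi$.}
For each small $\Delta$ choose $n\ge\Delta^{-2}$. Then choose $\Lambda\ge1/\Delta$ so large that \eqref{land} holds and the supremum in \eqref{flight} is at most $C\Delta$ for every $J$. Now let $\Delta\to0$.

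By \eqref{land} with $t_0=\tau$ we have $S_{2\kappa\tau}G_{J'}(\tau)\le K_2$ for every $J'$. The flux in $[0,K_2]$ is fixed, so Lemma \ref{le.per} gives
$$
S_{3\kappa\tau}G_{J'}(\tau)\to\sum_{i\in J'}a_i\qquad\text{in }L^1_{\rm loc}(\R^d).
$$
The function $F_i(\tau)$ vanishes at distance greater than $3\kappa\tau L+\Delta$ from $Q_i$. Hence, by $(K_2)$, for $J'\subseteq J$ and small $\Delta$,
$$
S_{3\kappa\tau}F_J(\tau)\le S_{3\kappa\tau}G_{J'}(\tau)\qquad\text{outside }\bigcup_{i\in J\setminus J'}Q_i^\kappa .
$$
At each point $X$ we use this with $J'=\{i\in J\,|\,X\in Q_i^\kappa\}$. Note that the right-hand side is zero if $J'=\emptyset$. It follows that
$$
\int\Big(S_{3\kappa\tau}F_J(\tau)-\sum_{i\in J}a_i\chi_{Q_i^\kappa}\Big)^+\to0 .
$$
Since $T=\tau+3\kappa\tau$, condition $(D_2)$ now follows from Step 3, $(K_1)$ and \eqref{kappa}.

Next, $S_tg\le S_tG(0)$. Let $T_1:=(1+5\kappa/2)\tau<T$. By \eqref{land} with $t_0=0$ and Lemma \ref{le.per}, we have $S_{T_1}G(0)\le K_2$ and $S_{T_1}G(0)\to a$ in $L^1(\mathcal Q)$. Hence $\int(S_{T_1}g-a)^+\to0$. We apply Lemma \ref{le.sup} with $H=K_2$ and an interval $[k_-,k_+]\subset(a,a+1)$ in which $W_\varphi\ne0$. This gives $(D_3)$.

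In the original frame the slopes of $\tilde\psi$ beyond $K_2$ have modulus at most $\bar v+\Delta/\tau$. Therefore
$$
\Phi(H_j)\le LK_2+(\bar v+\Delta/\tau)H_j\le(\bar v+C\Delta)H_j\qquad(j\ge1).
$$
The function $\Phi$ is nondecreasing and $L$-Lipschitz. We use Step 3 for $t\le\tau$ and conservation of mass for $t>\tau$, and find
$$
\limsup_{\Delta\to0}\int_0^T\!\!\!\int\Phi(S_tg_J)\le\tau\bar v\int f_J+3\kappa\tau L\int f_J .
$$
By \eqref{kappa} this gives $(D_4)$. We now fix a sufficiently small $\Delta$.

\smallskip
\noindent\emph{Step 6. Smoothing.}
We return to the original frame. Beyond $K_1$ the successive slopes of $\tilde\psi$ are $V$ and $V+\nu_je-ce'$, $j=1,\dots,N$. In case $(ii)$, for small $\Delta$, all the $\nu_j$ are negative and all these slopes exceed $V'$. Thus $\tilde\psi$ has concave components and $V'<\tilde\psi'(\infty)\le V$.

Let $\rho$ be smooth, with $0\le\rho\le1$, $\rho=1$ in $[0,K_1-2/3]$ and $\rho=0$ in $[K_1-1/3,\infty)$. In the finite measure
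$$
\tilde\psi''=\rho\,\tilde\psi''+(1-\rho)\,\tilde\psi''
$$
we mollify the second term, and then integrate twice from $u=0$. This gives smooth fluxes which equal $\varphi$ in $[0,K_1-1]$, have the same slope at infinity as $\tilde\psi$, and converge to $\tilde\psi$ as in $(K_3)$. In case $(ii)$ their components are concave.

By Lemma \ref{le.pert} we obtain $(H_1)$ by adding arbitrarily small positive multiples of $\Theta_{K_1-1}$. This preserves concavity and slightly lowers each component of the slope at infinity. Since $K_1-1=\max\{K_0,a+1\}$, Lemma \ref{le.stab}-$(ii)$ completes the proof.
\end{proof}

\section{Nonuniqueness: Proofs}\label{sec.pr}

Throughout this section
$$
t_k:=\frac1k,\qquad T_k:=t_k-t_{k+1}=\frac1{k(k+1)}.
$$

\subsection{Passage to the limit}

\begin{lem}\label{le.glue}
Let $\varphi\in\mathcal X$ and $u_0\in\M$. For $k\ge k_1$ let $g^k$ be step functions such that $g^k\to u_0$ narrowly and $|\{g^k>0\}|\to0$. Let $\NN_k:=\NN(g^k;B_k,\ep_k)$, with $B_k\ge\|g^k\|_\infty$ and $\ep_k\to0$. Suppose that there is a summable sequence $(C_k)$ such that
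$$
S_{T_k}w\in\NN_k,\qquad\int_0^{T_k}\!\!\!\int\Phi(S_tw)\le C_k\qquad\text{for all }w\in\NN_{k+1}.
$$
Then $(P)$ has a regular entropy solution $u$ with $u(t_k)\in\NN_k$ and $\|u(t_k)-g^k\|_1\to0$. Moreover, $u(t)\to0$ in measure as $t\to0^+$.
\end{lem}

\begin{proof}
Set $u_n(t):=S_{t-t_n}g^n$ for $t\ge t_n$. For $n\ge k$ we have $u_n(t_k)\in\NN_k$. By conservation of mass,
$$
\|u_n(t_k)-g^k\|_1\le2\ep_k+\Big|\int g^n-\int g^k\Big| .
$$
The right-hand side tends to zero as $k\to\infty$, uniformly in $n\ge k$. By $(K_1)$, the functions $u_n(t)$ converge in $L^1(\R^d)$, uniformly for $t$ bounded away from $0$. The limit $u$ satisfies $u(t_k)\in\NN_k$ and $\|u(t_k)-g^k\|_1\to0$. It is a Kru\v zkov solution, bounded by $B_k$, for $t\ge t_k$.

Since $\sum C_k<\infty$, the flux $\varphi(u)$ is integrable up to $t=0$. Hence $\int u(t)\zeta$ has a limit as $t\to0^+$ for every bounded Lipschitz function $\zeta$. This limit can be computed along $(t_k)$, so $u(t)\to u_0$ narrowly.

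Finally, $\int\min\{u(t),1\}=\int u(t)-\int(u(t)-1)^+$ is nondecreasing in $t$. At $t=t_k$ it is at most $|\{g^k>0\}|+\ep_k$, which tends to zero.
\end{proof}

\subsection{A sequence of delivery problems}\label{ss.tree}
We now describe a sequence of problems which does not depend on $u_0$. The datum enters only afterwards, through a choice of subsets $J$.

Let $\mathcal P_0$ be the partition of $\R^d$ into half-open unit lattice cubes. Let $\mathcal P_{k+1}$ be obtained by halving each box of $\mathcal P_k$ in the direction $e^{(k)}$, where $e^{(0)},e^{(1)},\dots$ runs cyclically through $e_1,\dots,e_d$. The boxes of $\mathcal P_k$ have side $r_k:=2^{-\lfloor k/d\rfloor}$ in the direction $e^{(k)}$. Let $p_k\in\R^d$ satisfy $p_k\to0$ and $\sum|p_k-p_{k+1}|<\infty$, and set
$$
m_k:=8^{-k}(1+1/k).
$$
A \emph{$k$-packet in $P\in\mathcal P_k$} is a step function of integral $m_k$ which vanishes outside $P+p_k$.

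Given a finite indexed family $\mathcal A_k$ of $k$-packets, we define a problem $(D^k)$ with $T=T_k$ and $e=e^{(k)}$. Consider all quadruples $(q,s,P',\iota)$, where $q\in\mathcal A_k$ is a packet in some $P$, $s\in\{1,\dots,8\}$, $P'\in\mathcal P_{k+1}$ is one of the two halves of $P$, and $\iota\in\{0,1\}$. For each quadruple, write $q/8$ as a sum of terms $a_i\chi_{Q_i}$, with each $Q_i$ contained in one half of $P+p_k$. Choose $z_i\in\{0,\pm r_k/2\}$ such that $Q_i+z_ie\subseteq P'+p_k$, and put
\begin{equation}\label{vel}
\vv_i:=\frac{p_k-p_{k+1}-z_ie}{T_k},\qquad\text{so that}\qquad Q_i-T_k\vv_i\subseteq P'+p_{k+1}.
\end{equation}
Problem $(D^k)$ consists of all these triples, with distinct indices for distinct quadruples. Set $B_k:=1+\sum a_i$.

It remains to choose the accuracy $\ep_k$ of $(D^k)$. We take it rational, with
$$
\ep_k\le2^{-k},\qquad(1-\ep_k)\,m_k/8>m_{k+1}.
$$
If $(D^k)$ is preceded by a problem which has already been solved, we also require that
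\begin{equation}\label{rule}
\ep_k\le\text{the number $\delta$ of Lemma \ref{le.stab}-$(i)$ for that problem, with }H=B_k .
\end{equation}
This is not circular, because $B_k$ does not depend on $\ep_k$.

Suppose that $(g_i)$ solves $(D^k)$. By $(D_1)$ and \eqref{vel}, the sum of the $g_i$ belonging to a quadruple $(q,s,P',\iota)$ vanishes outside $P'+p_{k+1}$ and has integral greater than $m_{k+1}$. Multiplying this sum by a constant less than $1$, we obtain a $(k+1)$-packet in $P'$. We call it a \emph{child} of $q$. The children of distinct quadruples are positive on disjoint sets. We let $\mathcal A_{k+1}$ be a finite family of $(k+1)$-packets which contains all the children, and we continue.

For compactly supported $u_0\in\M$ and $P\in\mathcal P_k$ define
$$
n_k(P):=\lceil8^ku_0(P)\rceil+1\ \text{ if }u_0(P)>0,\qquad n_k(P):=0\ \text{ otherwise}.
$$
At most $C2^k$ boxes of $\mathcal P_k$ have $u_0(P)>0$. Hence
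\begin{equation}\label{count}
\sum_{P\in\mathcal P_k}|m_kn_k(P)-u_0(P)|\le\frac{u_0(\R^d)}k+C4^{-k}\to0 .
\end{equation}

\begin{lem}\label{le.sel}
Suppose that the above construction has been carried out for all $k\ge k_1$, and that the estimates \eqref{stab} provided by \eqref{rule} all hold for the same flux $\varphi\in\mathcal X$. Let $u_0\in\M$ be nonzero and compactly supported, and suppose that $\mathcal A_{k_1}$ contains at least $n_{k_1}(P)$ packets in each $P\in\mathcal P_{k_1}$.

Then $(P)$ has regular entropy solutions $u^\sigma$, $\sigma\in\{0,1\}^\N$, which satisfy \eqref{far} and tend to zero in measure as $t\to0^+$. Moreover, $u^\sigma(t_{k_1})\in\NN(\sum_{q\in\mathcal A_{k_1}}q;B_{k_1},\ep_{k_1})$.
\end{lem}

\begin{proof}
Index $\sigma$ by the integers $k\ge k_1$. For each such $k$ we select $n_k(P)$ packets of $\mathcal A_k$ in each $P\in\mathcal P_k$. For $k=k_1$ this is possible by assumption. If $u_0(P)>0$ and $P',P''$ are the halves of $P\in\mathcal P_k$, then
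$$
n_{k+1}(P')+n_{k+1}(P'')\le8^{k+1}u_0(P)+4\le8\,n_k(P).
$$
Hence we can make the selection at level $k+1$ among the children of the selected $k$-packets, always with $\iota=\sigma_k$, and using each pair $(q,s)$ at most once.

Let $g^k$ be the sum of the selected $k$-packets. Then $\|g^k\|_\infty\le B_k$ and $|\{g^{k+1}>0\}|<\ep_k$. By \eqref{count}, $g^k\to u_0$ narrowly. Let $J$ be the set of indices of $(D^k)$ which belong to the selected quadruples. By construction,
$$
g^{k+1}\le g_J,\qquad f_J\le g^k .
$$
Thus \eqref{stab}, \eqref{vel} and \eqref{rule} give the hypotheses of Lemma \ref{le.glue}, with
$$
C_k=\big(|p_k-p_{k+1}|+r_k\big)\int g^k+\ep_k .
$$
Let $u^\sigma$ be the resulting solution.

If $\sigma_l\ne\sigma_l'$, the two selections have no packet in common at any level $k>l$. The two functions $g^k$ are then positive on disjoint sets. Therefore $\|u^\sigma(t_k)-u^{\sigma'}(t_k)\|_1\to2u_0(\R^d)$. The distance is monotone in $t$, so \eqref{far} follows.
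\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{th.gen}]
Call a step function, or a problem $(D)$, \emph{rational} if all the numbers which define it are rational. There are countably many rational problems. Let $\mathcal G$ be the set of fluxes satisfying $(H_1)$ for which all of them have a solution.

We first show that $\mathcal G$ is residual. For each $m\in\N$, the condition $|\{W_\varphi=0\}\cap[0,m]|<1/m$ defines an open subset of $\mathcal X$. By a cutoff and Lemma \ref{le.pert}, every nonempty open set $\mathcal U\subset\mathcal X$ contains a flux $\varphi$ which satisfies $(H_1)$ and has bounded derivative. So $(H_1)$ defines a dense $G_\delta$ set. For large $K_0$, the set $\mathcal U$ contains all smooth fluxes equal to this $\varphi$ in $[0,K_0]$. By Proposition \ref{pr.key}-$(i)$ and Lemma \ref{le.stab}-$(ii)$, the fluxes for which a given problem has a solution therefore contain a dense open set. Hence $\mathcal G$ is residual.

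Fix $\varphi\in\mathcal G$. A solution of a rational problem can be made rational by slightly decreasing the $g_i$. Hence the construction of Subsection \ref{ss.tree}, with $p_k=0$, can be continued indefinitely from any family of rational packets. It remains to connect the first family with $u_*$.

Let $M:=u_0(\R^d)$. Choose a rational step function $f$ and a rational $t'\in(0,t_*)$ such that
$$
\int f>M,\qquad\|f-u_*\|_1<\eta/5,\qquad\|S_{t_*-t'}f-f\|_1<\eta/5 .
$$
By \eqref{count} there is $k_1$ such that $t_{k_1}<t'$ and $\bar n\,m_{k_1}<\int f$, where $\bar n:=\sum_Pn_{k_1}(P)$. Split $f$ into $\bar n$ parts, each equal to $f/\bar n$, and assign $n_{k_1}(P)$ of them to each $P\in\mathcal P_{k_1}$.

We now solve $d$ preliminary rational problems, with $T=(t'-t_{k_1})/d$ and $e=e_1,\dots,e_d$ in turn. In the $r$-th problem, write each part as a sum of terms $a_i\chi_{Q_i}$ with $Q_i$ short in the direction $e_r$. Choose $\vv_i$ parallel to $e_r$, in such a way that the $r$-th projection of $Q_i-T\vv_i$ lies in the $r$-th projection of the assigned box $P$. Then replace each part by the sum of the corresponding $g_i$.

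The accuracy of the first problem is taken below $\eta/5$, and each later one is subject to the rule \eqref{rule}. All of them are taken so small that every part keeps an integral greater than $m_{k_1}$. After $d$ steps each part vanishes outside its assigned box. Multiplying the parts by constants less than $1$, we obtain a family $\mathcal A_{k_1}$ of rational packets.

We continue as in Subsection \ref{ss.tree}, applying \eqref{rule} also to $\ep_{k_1}$. Let $u$ be one of the solutions given by Lemma \ref{le.sel}. Using \eqref{stab} for the $d$ preliminary problems, we get $\int(u(t')-f)^+\le\eta/5$. Hence
$$
\|u(t')-f\|_1\le\frac{2\eta}5+\int f-M<\frac{3\eta}5 .
$$
By $(K_1)$ and the choice of $f$ and $t'$, we conclude that $\|u(t_*)-u_*\|_1<\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.conc}]
Here the flux is constructed together with the packets. Let
$$
V_k:=\Big(\frac1k,\dots,\frac1k\Big),\qquad p_k:=\sum_{l\ge k}T_l\Big(V_l-\frac{T_l}2\,e^{(l)}\Big).
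$$
Fix $k_0$ such that $r_k<T_k^2$ for $k\ge k_0$. For these $k$ the velocities \eqref{vel} satisfy
\begin{equation}\label{window}
\vv_i=V_k-\Big(\frac{T_k}2+\frac{z_i}{T_k}\Big)e^{(k)}\in V_k-(0,T_k)\,e^{(k)},\qquad\text{hence}\quad\vv_i>V_{k+1}.
\end{equation}
Besides the children of the previous family, we include in $\mathcal A_k$ exactly $k8^k+1$ copies of $m_k|P|^{-1}\chi_{P+p_k}$ for each $P\in\mathcal P_k$ which meets the ball $\{|x|\le k\}$. The family $\mathcal A_{k_0}$ consists of these copies only.

Let $\varphi_{k_0}$ have components $u+1-\exp(-ru)$, $r=1,\dots,d$. Suppose that we have a flux $\varphi_k$ which satisfies $(H_1)$, has concave components, and has $\varphi_k'(\infty)\ge V_k$. If $k>k_0$, suppose also that $\varphi_k'(\infty)<V_{k-1}$ and that $(D^{k-1})$ has been solved for $\varphi_k$.

Define $(D^k)$, using $\varphi_k$ in \eqref{rule}. Choose $K^{(k)}\ge\max\{B_k,k\}$. If $k>k_0$, we also require that $K^{(k)}\ge K^{(k-1)}$ and $\varphi_k'(K^{(k)})\le V_{k-1}$. By \eqref{window} we can apply Proposition \ref{pr.key}-$(ii)$ with $K_0=K^{(k)}$, $V=V_k$ and $V'=V_{k+1}$. This gives $\varphi_{k+1}$ and a solution of $(D^k)$, and completes the induction.

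The fluxes $\varphi_k$ converge to a flux $\varphi$ which equals $\varphi_k$ in $[0,K^{(k)}]$ for every $k$. It satisfies $(H_1)$, its components are concave, $\varphi'>0$, and $\varphi'(K^{(k)})\to0$. No component is affine on an interval, since $W_\varphi$ would vanish there. Thus $(H_2)$ holds.

The estimates \eqref{stab} for $(D^{k-1})$ with $H=B_k$ involve the flux only in $[0,B_k]$, so they hold for $\varphi$. Given $u_0$, choose $k_1\ge k_0$ such that $u_0(\R^d)\le k_1$ and $u_0$ is supported in $\{|x|\le k_1\}$. Then $\mathcal A_{k_1}$ contains enough packets, and Lemma \ref{le.sel} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.sing}]
Since $\varphi$ is globally Lipschitz, $S_t$ acts on all nonnegative integrable functions, and every entropy solution satisfies $u(t)=S_{t-s}u(s)$ for $0<s<t$.

The case $u_{0s}=0$ is classical. The function $S_tu_0$ satisfies \eqref{ent0}. Conversely, \eqref{ent0} gives
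$$
\limsup_{t\to0^+}\int|u(t)-k|\,\rho\le\int|u_0-k|\,\rho\qquad(k\ge0,\ 0\le\rho\in C^1_c(\R^d)).
$$
A partition of unity then shows that $u(t)\to u_0$ in $L^1_{\rm loc}(\R^d)$. By the narrow convergence this also holds in $L^1(\R^d)$, so $u(t)=S_tu_0$.

Now let $u_{0s}\ne0$. Let $\mu_1,\mu_2,\dots$ be the nonzero restrictions of $u_{0s}$ to the cubes of $\mathcal P_0$. For $m\ge1$ let $u^{(m)}$ be a solution with datum $\mu_m$ given by Theorem \ref{th.conc}, and let $u^{(0)}(t):=S_tu_{0r}$. For $m\ne m'$, every narrow limit point of $\min\{u^{(m)}(t),u^{(m')}(t)\}$ as $t\to0^+$ lies below two mutually singular measures. Hence this minimum tends to zero in $L^1(\R^d)$. Since the masses are summable, the function $w(t):=\sup_mu^{(m)}(t)$ satisfies
$$
\Big\|w(t)-\sum_{m\ge0}u^{(m)}(t)\Big\|_1\to0\qquad\text{as }t\to0^+ .
$$

By comparison, $S_{t-s}w(s)\ge w(t)$ for $0<s<t$. Therefore $S_{t-s}w(s)$ increases as $s$ decreases to $0$. Its limit $u(t)$ has integral $u_0(\R^d)$, and satisfies $u(t)\ge w(t)$ and $u(t)=S_{t-s}u(s)$. Setting $\rho(t):=\sum_{m\ge1}u^{(m)}(t)$, we obtain
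\begin{equation}\label{super}
\|u(t)-u_{0r}-\rho(t)\|_1\to0\qquad\text{as }t\to0^+ .
\end{equation}
Moreover, $\rho(t)\to u_{0s}$ narrowly and $\int\min\{\rho(t),1\}\to0$. In particular, $u$ is an entropy solution of $(P)$.

Let $E$ be as in \eqref{ent0}. By convexity, for every $\eta>0$ there is $C_\eta$ such that
$$
0\le C_E\rho-\big[E(u_{0r}+\rho)-E(u_{0r})\big]\le C_E\rho-\big[E(\rho)-E(0)\big]\le\eta\rho+C_\eta\min\{\rho,1\}.
$$
Together with \eqref{super}, this shows that $E(u(s))\to E(u_{0r})+C_Eu_{0s}$ in the sense of measures as $s\to0^+$. Letting $s\to0^+$ in the entropy inequality on $\R^d\times(s,\infty)$ gives \eqref{ent0}.

Finally, let $u^{(1)}$ run through the family $(u^\sigma)$ associated with $\mu_1$, and keep the other $u^{(m)}$ fixed. By \eqref{far} and \eqref{super}, the resulting solutions are pairwise distinct. If $u_0$ is singular and compactly supported, the argument with $E$ applies directly to $\rho=u^\sigma$, where $u^\sigma$ are the regular solutions of Theorem \ref{th.conc} with datum $u_0$.
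\end{proof}

\end{document}
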